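\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{Existence of choreographies of every topological type\\ in the planar $N$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The figure-eight, the super-eight and the linear chains of Yu are choreographies of the planar Newtonian $N$-body problem with equal masses. For each $N$ they occupy finitely many of the infinitely many connected components of the space of choreographic loops.

We prove that for $N\ge4$ every component contains infinitely many solutions. This remains true when a rotation or reflection symmetry of order prime to $N$ is prescribed. The solutions are not obtained as minimizers. We minimize the action among paths with prescribed collisions, and then replace each collision by a collision-free encounter of three bodies which performs a given braid.
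\end{abstract}

\section{Main result}

The planar $N$-body problem with equal masses is
\begin{equation}\label{nbd}
\ddot q_j=-\sum_{l\ne j}\frac{q_j-q_l}{|q_j-q_l|^3},\qquad q_j\in\mathbb C,\quad j=1,\dots,N .
\end{equation}
A simple choreography is a periodic solution in which all bodies run along one closed curve at equal time lags. Chenciner and Montgomery \cite{CM} established the figure-eight. Gerver's super-eight was established by Kapela and Zgliczy\'nski \cite{KZ} with a computer, and by Shibayama \cite{Sh} variationally. Yu \cite{Yu} then obtained at least $2^{N-3}+2^{[(N-3)/2]}$ choreographies for every $N$. Their braids were determined in \cite{KKS}.

The space of collision-free choreographic loops has infinitely many connected components. For a strong force each of them contains a solution \cite{CGMS}, also under further symmetry constraints \cite{MS}. For Newton's force it has not been known which components contain one. Three methods have been used to prescribe the topology of a solution.
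\begin{description}
\item[Minimization] This is the method of \cite{CM,Sh,Yu}. A minimizing sequence may leave its component through a collision, and numerical evidence suggests that some components have no minimizer (see \cite{MS}).
\item[Triple collision] Building on \cite{Moe}, Moeckel and Montgomery \cite{MM} realized every free homotopy class of shapes of three nearly equal masses. Their solutions are periodic only up to a rotation.
\item[Singular perturbation] One replaces a body by a tight binary \cite{FG}, or shadows a chain of collision orbits \cite{BM}. In the first case the binary winds many times, and in the second some masses are small.
\end{description}

We combine the three methods. The bodies are grouped into tight binaries and single bodies, which alternate along a line and bounce off each other. At each bounce three bodies come together and perform a prescribed braid, which may exchange their roles. The turns made by the binaries between the bounces cancel exactly.

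Let $k\ge1$ be prime to $N$, and let $S_0\in O(2)$ satisfy $S_0^k=\mathrm{Id}$. Denote by $\mathcal C(N,k,S_0)$ the space of continuous curves $\gamma:\mathbb R/\mathbb Z\to\mathbb C$ such that
\[
\gamma(t+1/k)=S_0\gamma(t),\qquad \gamma(t+j/N)\ne\gamma(t)\quad(0<j<N).
\]

\begin{theorem}\label{main}
Let $N\ge4$. Every connected component of $\mathcal C(N,k,S_0)$ contains infinitely many curves $\gamma$ for which $q_j(t)=\gamma(t+j/N)$ solves \eqref{nbd}.
\end{theorem}

Solutions are counted modulo isometries and time shifts. The case $k=1$ covers all choreography classes. The other cases give the symmetry groups $C(N,k/\ell)$ with $\gcd(N,k)=1$ and $C'(N,2)$ of \cite{MS}. We do not treat symmetries which reverse time or act trivially on it.

For $S\in O(2)$ and a permutation $\sigma$, let $\Lambda(S,\sigma)$ be the space of continuous collision-free paths with $q_{\sigma(j)}(t+1)=Sq_j(t)$. Since $\mathbb Z_N\times\mathbb Z_k$ is cyclic, $\mathcal C(N,k,S_0)$ is such a space after a scaling. Hence Theorem \ref{main} is contained in the following.

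\begin{theorem}\label{gen}
Let $N\ge4$. For all $S$ and $\sigma$, every connected component of $\Lambda(S,\sigma)$ contains infinitely many solutions of \eqref{nbd}.
\end{theorem}

Trivial $S$ and $\sigma$ correspond to the question on pure braids in \cite{Moore,Mont}, for equal masses. The symmetric cases do not follow from that one, because a solution with the pure braid of a choreography need not be a choreography. For three bodies we obtain every class up to full turns.

\begin{theorem}\label{three}
Let $N=3$ and $q\in\Lambda(\mathrm{Id},\sigma)$. For every integer $m$ with $|m|$ large, the component of $e^{2\pi imt}q(t)$ contains a solution of \eqref{nbd}.
\end{theorem}

Section 2 collects known results. In Section 3 we construct a generalized solution with collisions. Sections 4 and 5 construct the three-body encounters, which must avoid triple and binary collisions. In Section 6 we insert them into the generalized solution. Appendices A and B prove an isolation property used in Section 3.

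\section{Braids and triple collision}

Let $B_N$ be the fundamental group of the space of unordered configurations, based at a real configuration. Its standard generators are $b_1,\dots,b_{N-1}$. We write $\Delta^2$ for the full twist of three strands.

If $S$ is the rotation by $\theta$, we read braids in the frame which turns uniformly by $\theta$ in one period. If $S$ is a reflection, we may take it to be complex conjugation. In both cases a component of $\Lambda(S,\sigma)$ is represented by some $\beta\in B_N$. It suffices to find solutions homotopic to $\beta$ among unordered paths with the symmetry $S$, because the homotopy lifts and provides the labels. The period is irrelevant, by scaling.

Consider three unit masses with energy $-1/2$ and angular momentum $J$. Let $r^2$ be the moment of inertia. The shape $\omega$ is a unit vector of $\mathbb R^3$, and the shape sphere carries $1/4$ of the round metric. The potential is $-U(\omega)/r$, where
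\[
U(\omega)=\sum_{l=1}^3(1-\omega\cdot c_l)^{-1/2}
\]
and the binary collisions $c_l$ are equally spaced on the equator. Put $v=r^{1/2}\dot r$, $w=r^{3/2}\dot\omega$, $j=Jr^{-1/2}$ and ${}'=r^{3/2}d/dt$. McGehee's equations \cite{Mc74,Moe} are
\begin{equation}\label{mcg}
\begin{gathered}
r'=vr,\qquad j'=-\tfrac12vj,\qquad v'=\tfrac12v^2+|w|^2+j^2-U,\\
\omega'=w,\qquad w'=\nabla U-\tfrac12vw+2j\,iw,\qquad r=2U-v^2-|w|^2-j^2 .
\end{gathered}
\end{equation}
Here $w'$ is a covariant derivative and $i$ is a quarter turn. For $J=0$ we have
\begin{equation}\label{sund}
(v^2+r)'=v|w|^2 .
\end{equation}

The critical points of $U$ are the Lagrange poles $L,\bar L$, where $U=3$, and three Euler points $E=-c_l$, where $U=5/\sqrt2$. Each gives two equilibria $v=\pm\sqrt{2U}$, denoted $L^\pm$, $\bar L^\pm$, $E^\pm$. The Hessian of $U$ is $\frac92\mathrm{Id}$ at the poles. At $E$ it is $-7/\sqrt2$ along the meridian and $29/\sqrt2$ along the equator. So for $J=0$ the eigenvalues at $E^+$ are $v$ times
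\begin{equation}\label{eig}
1,\qquad 1.47\ldots,\qquad -1.97\ldots,\qquad -\tfrac14\pm i\sqrt{51/80}.
\end{equation}
The first three belong to the collinear problem.

\begin{proposition}[\cite{Bel}]\label{bel}
A smooth flow is $C^1$-linearizable at a hyperbolic equilibrium if its eigenvalues satisfy $\operatorname{Re}\lambda_1\ne\operatorname{Re}\lambda_2+\operatorname{Re}\lambda_3$ whenever $\operatorname{Re}\lambda_2<0<\operatorname{Re}\lambda_3$.
\end{proposition}

By \eqref{eig} this applies at $E^+$.

\begin{proposition}[\cite{Mc73}]\label{par}
In the regularized collinear three-body problem at a fixed negative energy, the states for which the third body escapes with limiting speed zero form a real analytic submanifold.
\end{proposition}

\section{Construction of a generalized solution}

Take $n\ge3$ bodies $x_1,\dots,x_n$ whose masses $m_j$ are alternately $1$ and $2$ and add up to $N$. This is possible for every $N\ge4$. The heavy bodies are numbered separately by $k=1,2,\dots$. For $\delta\ge0$ put
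\[
t_{2p}=p(1+\delta)-\delta/2,\qquad t_{2p+1}=p(1+\delta)+\delta/2,\qquad T_0=2(1+\delta).
\]
At the times $t_{2p}$ and $t_{2p+1}$, which form the $p$-th \emph{visit}, we let the pairs $(j,j+1)$ with $j\equiv p\pmod2$ collide. For $\delta=0$ the two collisions merge into one. More generally, given small shifts $s=(s_k)$, all collisions of the heavy body $k$ are delayed by $s_k$.

A \emph{generalized solution} is a continuous path which has exactly these collisions, solves Newton's equations elsewhere, and conserves the momentum of each colliding pair. The energy and the direction of a pair may jump. The total angular momentum is constant.

We describe such paths by finitely many data. Let $y=Re^{i\varphi}$ be the vector from the heavy to the light body of a pair, and put $h=\frac12|\dot y|^2-3/R$ and $\Gamma=y\wedge\dot y$. Then $\ddot y=-3y/R^3+\mathsf M(t,y)y$, where the matrix $\mathsf M$ is determined by the other bodies. At a collision time $t_*$ we have $R\asymp|t-t_*|^{2/3}$ and $\Gamma\to0$, and $h,\varphi$ have one-sided limits $h^\pm,\varphi^\pm$ \cite{Sp}. Thus
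\begin{equation}\label{int}
\begin{gathered}
R^{3/2}=\frac32\Big|\int_{t_*}^t\sqrt{6+2hR-\Gamma^2/R}\,\Big|,\qquad
h=h^\pm+\int_{t_*}^t\dot y\cdot\mathsf My,\\
\Gamma=\int_{t_*}^t y\wedge\mathsf My,\qquad
\varphi=\varphi^\pm+\int_{t_*}^t\Gamma/R^2 .
\end{gathered}
\end{equation}
Take as unknowns the continuous functions $R/|t-t_*|^{2/3}$, $h-h^\pm$, $\Gamma/|t-t_*|^{4/3}$ and $\varphi-\varphi^\pm$ on a \emph{window} $|t-t_i|\le T$. The right sides have Lipschitz constant $O(T^{2/3})$ in the unknowns and in $\mathsf M$. So for small $T$ there is a unique solution, even if $\mathsf M$ is only continuous in $t$.

Call each colliding pair and each remaining body a \emph{cluster}. By a second contraction, the motion in the window is determined by the numbers $h^\pm,\varphi^\pm$ and by the positions and velocities at $t_i$ of the centers of the clusters. With the center of mass fixed, these are $4(n-1)$ numbers. Let $W$ denote these data for all windows.

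Generalized solutions are the solutions of the \emph{matching equations}, which require the motions issued from consecutive windows to agree at the midpoint between them. These equations are $C^1$ in $W$. They and their $W$-derivatives are jointly continuous in $W$ and the collision times. A \emph{Jacobi field} is a solution of their linearization in $W$. Near a collision it varies $y$ by $O(|t-t_*|^{2/3})$ and $\dot y$ by $O(|t-t_*|^{-1/3})$. The rotation field $ix$ is a Jacobi field.

\begin{proposition}\label{outer}
There is an odd integer $K$ such that for $\delta=1/K$ the following holds. There are an arbitrarily small closed ball $\mathcal B$ about $0$ in $\{s_1=0\}$, a number $\vartheta_0>0$, and a continuous family of generalized solutions $x^{s,\vartheta}$, $s\in\mathcal B$, $|\vartheta|\le\vartheta_0$, with $x(t+T_0)=e^{i\vartheta}x(t)$, such that:
\begin{enumerate}
\item[(a)] $x^{s,0}$ is real and $x_1\le\dots\le x_n$.
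\item[(b)] For every $P\ge1$, each Jacobi field with $\eta(t+PT_0)=e^{iP\vartheta}\eta(t)$ is a multiple of the rotation field.
\item[(c)] Let $B_k(s,\vartheta)$ be the sum of $h^+-h^-$ over the collisions of the heavy body $k$ in one period. Then $(B_k(\cdot,\vartheta))_{k\ne1}$ has no zero on $\partial\mathcal B$ and has nonzero degree.
\end{enumerate}
\end{proposition}

For $N=4$ there is one heavy body and (c) is empty. We start from $\delta=0$ and $s=0$. The solution in this case is the Schubart-like orbit of Yu \cite{Yu22}. We include a proof because we need formula \eqref{tension}.

\begin{lemma}\label{exist}
For $\delta=0$ the action on $[0,1]$ has a minimizer among real paths with the prescribed collisions. Reflected in time, it is a generalized solution with $x_1\le\dots\le x_n$.
\end{lemma}

\begin{proof}
Join the intervals $\{j\}\times[0,1]$ into one arc $\mathcal Z$ by identifying $(j,p)$ with $(j+1,p)$ for $p\in\{0,1\}$, $p\equiv j$. A path is a continuous function $x$ on $\mathcal Z$. Replacing it by the increasing function with the same speed $u=|\dot x|$ does not increase the action. Then $x_l(t)-x_j(t)$ is the integral $r_{jl}(t)$ of $u$ over the subarc $\mathcal Z_{jl}(t)$ from $(j,t)$ to $(l,t)$. The action is coercive and weakly lower semicontinuous in $u\in L^2$, $u\ge0$, so it has a minimizer.

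Nonnegative variations of $u$ give $mu\ge\Pi$, where
\begin{equation}\label{tension}
\Pi(\ell)=\sum_{j<l}\int_{\{t:\ \ell\in\mathcal Z_{jl}(t)\}}\frac{m_jm_l}{r_{jl}(t)^2}\,dt,\qquad \ell\in\mathcal Z .
\end{equation}
Hence $u>0$, and there is no other collision. Multiplicative variations now give $mu=\Pi$. Differentiating this identity gives Newton's equations. At $t=0$ and $t=1$ it shows that every cluster has momentum zero, so the path can be reflected.
\end{proof}

\begin{lemma}\label{nondeg}
A complexified Jacobi field $\eta$ along this solution is a multiple of the rotation field in each of the following cases:
\begin{enumerate}
\item[(i)] $\eta$ is $T_0$-periodic;
\item[(ii)] $\eta$ does not vary the angular momentum, and $\eta(t+T_0)-z\eta(t)$ is a multiple of the rotation field for some $|z|=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta^\parallel,\eta^\perp$ be the components along and across the line. The rotation field is $(0,x)$. The second variation of the action is
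\[
Q=\int\sum_jm_j|\dot\eta_j|^2+\sum_{j<l}\frac{m_jm_l}{r_{jl}^3}\Big(2|\eta_j^\parallel-\eta_l^\parallel|^2-|\eta_j^\perp-\eta_l^\perp|^2\Big)dt .
\]
On each interval $[p,p+1]$ write $d\eta^\perp=\psi\,dx$ along $\mathcal Z$. Since $mu=\Pi$, the transverse part of $Q$ equals
\[
\sum_{j<l}\int\frac{m_jm_l}{r_{jl}^2}\Big(\int_{x_j}^{x_l}|\psi|^2dx-\frac1{r_{jl}}\Big|\int_{x_j}^{x_l}\psi\,dx\Big|^2\Big)dt .
\]
By the Cauchy--Schwarz inequality $Q\ge0$, with equality only if $\eta^\parallel=0$ and $\psi$ is constant. The constants of consecutive intervals agree, because $x(p)\ne0$.

It remains to see that $Q=0$ over a period. Integration by parts leaves only the increment of $\sum m_j\bar\eta_j\cdot\dot\eta_j$, which is continuous at the collisions. In case (i) the increment vanishes. In case (ii) it is a combination of the limits at $t=0$ of $\sum m_jx_j\dot x_j$, $\sum m_j\bar\eta_j^\perp\dot x_j$ and $\sum m_jx_j\dot\eta_j^\perp$. The first two vanish since the clusters are at rest. The third is then the variation of the angular momentum.
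\end{proof}

\begin{proof}[Proof of Proposition \ref{outer}]
First let $s=0$ and let $\delta$ be small. On each short interval put $t=t_{2p}+\delta\hat t$ and $y=\delta^{2/3}\hat y$. This replaces $\mathsf M$ by $\delta^2\mathsf M$. At the midpoint we match the states of the centers, $\hat R$, $d\hat R/d\hat t$, $\varphi$ and $\delta^{-2}\hat\Gamma$. In the scaled data these equations and their derivatives extend continuously to $\delta=0$.

For $\delta=0$ they say that the centers keep their state, that $\hat y$ is a rectilinear Kepler motion of period one, and that
\[
e^{i\varphi}\wedge\mathsf M(t_{2p},0)e^{i\varphi}=0 .
\]
On the line $\mathsf M=\mathrm{diag}(2c,-c)$ with $c>0$, so $\varphi=0,\pi$ are simple roots. The Kepler period has nonzero derivative in the energy. Thus the data of the short intervals can be eliminated nondegenerately, and what remains is the problem with $\delta=0$. Its collinear linearization is invertible by Lemma \ref{nondeg}. So the real solution persists for small $\delta$. Properties (i) and (ii) persist too, since each says that a compact family of matrices has one-dimensional kernels. We fix $\delta=1/K$ with $K$ odd and large.

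Now fix one of the angles $\varphi^\pm$, and allow a jump $\kappa_1ix$ of the velocities at one midpoint. Conservation of the angular momentum forces $\kappa_1=0$, also in the linearized equations. By (i) the implicit function theorem gives $x^{s,\vartheta}$. Uniqueness gives (a).

Properties (i) and (ii) hold for small $(s,\vartheta)$ in the rotating frame. Decompose a field as in (b) into eigenvectors of the shift by $T_0$. An eigenvector with eigenvalue $z\ne1$ cannot vary the angular momentum. So (i) and (ii) give (b).

The total energy is periodic, so $\sum_kB_k=0$. By time reversal and uniqueness, $B(\cdot,0)$ is odd. Its zero $s=0$ is isolated, by Appendix A for $N\ge6$ and by Appendix B for $N=5$. By Borsuk's theorem its degree on a small ball is odd. This persists for small $\vartheta$.
\end{proof}

\section{Elimination of triple collisions}

In this section and the next we consider \eqref{mcg}. A \emph{link} is an orbit with $J=0$ and without binary collision, along which the unstable manifold of $L^+$ or $\bar L^+$ meets the stable manifold of $L^-$ or $\bar L^-$ transversally. We use the two homothetic orbits, and six links which run along the three meridians through the Euler points, in both directions.

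A \emph{word} is a sequence of these links in which each starts at the pole where the previous one ends. The sphere minus the binary collisions retracts onto the three meridians. So words represent all homotopy classes of paths between poles.

An \emph{ejection segment} is an initial piece, without binary collision, of an orbit with $J=0$ and $r>0$ issued from $L^+$ or $\bar L^+$. A \emph{collision segment} is the time reverse of one. The \emph{rotation} of a solution is the increment of $\arg(q_2-q_1)$.

\begin{proposition}\label{hub}
Let $D^-,D^+$ be compact families of collision and ejection segments. For all small $J_0$ and for $0<J\le J_0$ the following holds.
\begin{enumerate}
\item[(a)] Let $\xi^\pm\in D^\pm$, and let a finite word join their poles. There is a collision-free solution, continuous in $(\xi^-,\xi^+,J)$, which follows $\xi^-$, the word and $\xi^+$. As $J\to0$ its shape curve and its reduced end states converge to those of this chain, uniformly in the word.
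\item[(b)] Each bi-infinite word is followed by a unique reduced orbit. For a closed word $\mathbf w$, let $\theta_{\mathbf w}(J)$ be the rotation over one period of the corresponding orbit. For fixed $J$, inserting $l$ copies of $\mathbf w$ into a word adds $l\theta_{\mathbf w}(J)+O(1)$ to the rotation.
\item[(c)] There are a null-homotopic closed word $\mathbf w$ and $J_1,J_2\in(0,J_0)$ with $0<\theta_{\mathbf w}(J_1)<\theta_{\mathbf w}(J_2)$.
\end{enumerate}
\end{proposition}

The links and their concatenation come from \cite{Moe,MM}, where topological transversality suffices. Part (c) will close the orbits in the inertial frame. It needs true transversality, which we prove first.

\begin{lemma}\label{links}
The eight links exist, and form a set invariant under relabelling and time reversal. Moreover $W^u(L^+)$ meets $W^s(E^+)$ transversally along an orbit on the meridian.
\end{lemma}

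\begin{proof}
The meridian carries the invariant isosceles problem, and $U$ increases along it from the poles to $E$. On $r=0$ we have $v'=|w|^2/2$ and $2U\ge v^2$. So the branch of $W^u(L^+)$ which starts toward $E$ stays between the poles and converges to $E^+$. In the isosceles problem $W^s(E^+)$ is open in $\{r=0\}$, and this intersection is transversal.

Nearby isosceles orbits of $W^u(L^+)$ pass close to $E^+$ and then follow the homothetic Euler orbit. On that orbit $v=-\sqrt{2U(E)}\tanh u$, with $u$ proportional to the time of \eqref{mcg}. The variation of the latitude satisfies
\begin{equation}\label{lat}
f_{uu}-\tanh u\,f_u+\tfrac{14}5f=0 .
\end{equation}
By Proposition \ref{bel} these orbits cut $\{v=0\}$ in a curve which, after magnification, tends in $C^1$ to a linear image of a logarithmic spiral. We identify its points with solutions of \eqref{lat}. The tangent at $f$ is the solution asymptotic to $f_u$ as $u\to-\infty$.

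At an odd $f$ the spiral crosses the axis $\omega=E$ transversally. By reversibility the corresponding orbit ends at $\bar L^-$, and $W^s(\bar L^-)$ cuts $\{v=0\}$ in the mirror image of the spiral. The two are transversal unless the tangent is an even solution $f_e$.

To exclude this, divide $f_e$ and $f_u$ by $\cosh^{1/2}u$. The quotients are even and solve
\[
z_{uu}+\big(\tfrac{51}{20}+c\operatorname{sech}^2u\big)z=0
\]
with $c=3/4$ and $c=-1/4$ respectively. With $\nu^2=51/20$, their Pr\"ufer angles satisfy $\phi_u=\nu+(c/\nu)\operatorname{sech}^2u\sin^2\phi$ and agree at $0$. At infinity they differ by a nonzero amount of size at most $1/\nu<\pi$. So $f_e$ and $f_u$ are not asymptotically proportional.

It remains to consider the variation $f$ normal to the meridian. Since the sphere has curvature $4$, it satisfies
\[
f''+\tfrac12vf'=(U_{nn}-4|w|^2)f .
\]
If $c\in[0,1]$ is the cosine of the latitude, the normal Hessian is
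\[
U_{nn}=\tfrac92(1-\tfrac c2)^{-5/2}-2c(1-\tfrac c2)^{-3/2}+2c(1+c)^{-3/2}\ge\tfrac92 .
\]
By \eqref{sund} and reversibility, $v^2+r\ge6$ on our orbits. Hence $4|w|^2\le20\sqrt2-24<9/2$. By the maximum principle no nonzero $f$ decays at both ends, which is the required transversality. The same argument treats the homothetic Lagrange orbits. The other links are obtained by relabelling.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hub} (a), (b)]
We study a passage near triple collision, with $\zeta=(\omega,w)$ in coordinates centered at $(L,0)$. Define $u$ by $\sinh u=v/j$. Then
\[
u'=\frac{U-r}{\sqrt{v^2+j^2}}>0,\qquad c:=r(v^2+j^2)=J^2\cosh^2u .
\]
For small $c$ the system takes the form $d\zeta/du=\mathcal F(u,c,\zeta)$. Here $\mathcal F(u,c,0)=0$, and the derivatives of $\mathcal F$ are bounded uniformly in $u$.

Linearize at $c=0$, $\zeta=0$, and turn the tangent plane with angular speed $j$. We get
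\[
f_{uu}+\tanh u\,f_u+(4\operatorname{sech}^2u-3)f=0 .
\]
A bounded solution decays like $e^{-(1+\sqrt{13})|u|/2}$, which is faster than $\operatorname{sech}^2u$. The function $\operatorname{sech}^2u$ solves the equation with $2$ in place of $3$. The maximum principle for $f\cosh^2u$ therefore gives $f=0$. So the linear system has an exponential dichotomy on $\mathbb R$.

Fix a small $c_0$ and let $J^2\cosh^2u_J=c_0$. By the Lyapunov--Perron contraction, there is a unique small solution on $[-u_J,u_J]$ with a given small stable component at $-u_J$ and a given small unstable component at $u_J$. The solution and its derivatives in these data are $O(e^{-\gamma(u_J-|u|)})$ for some $\gamma>0$. Hence near each end it converges as $J\to0$, in $C^1$ with respect to the data, to the collision or ejection orbit with the given datum. The passage contributes $\int j\to\int2\operatorname{sech}u\,du=2\pi$ to the rotation.

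Take $c_0$ so small that the links and $D^\pm$ cross $\{c=c_0\}$ in this neighborhood. For each letter of a word, the unknowns are the unstable datum at its start and the stable datum at its end. The equation says that the flow along the link joins the two passages. At $J=0$ these equations are uncoupled, and they are nondegenerate by transversality. For small $J$ the coupling between neighbors is $C^1$-small.

The contraction principle in the supremum norm now gives (a) and the uniqueness in (b). It also shows that the orbits form a hyperbolic set, and that the influence of a letter decays exponentially along the word. This gives the estimate in (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{hub} (c)]
Let $o$ be the homothetic link at $L$. Let $a_1,a_2,a_3$ be the words which go from $L$ along one meridian and come back along it. We treat them as single letters, and consider closed words in $o,a_1,a_2,a_3$. These are null-homotopic, and $\theta_{\mathbf w}(0+)$ is $2\pi$ times the number of passages. So it suffices to show that some $\theta_{\mathbf w}$ is not constant on $(0,J_0)$.

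Suppose that all are constant. The action $A_{\mathbf w}=\int p\cdot dq$ over a period satisfies $dA_{\mathbf w}=J\,d\theta_{\mathbf w}$, by the first variation formula. So it is constant too. The part $r\le r_0$ of a passage contributes $O(r_0^{1/2})$ to it. Hence $A_{\mathbf w}=A_{\mathbf w}(0+)$ is the sum of the actions of the letters.

Fix $J$. The form $\lambda=p\cdot dq-J\,d\arg(q_2-q_1)$ is a primitive of the reduced symplectic form. We have shown that its integral over a periodic orbit is a sum of constants attached to the letters.

Let $F$ be the return map to the section $\{c=c_0,\ v>0\}$ near $L$. Then $F^*\lambda-\lambda=d\Phi$, where $\Phi$ is the integral of $\lambda$ along the orbit. Consider the points with itineraries
\begin{align*}
z_{00}&=o^\infty.\,o^\infty,& z_{10}&=o^\infty a_1o^{l}.\,o^\infty,\\
z_{01}&=o^\infty.\,o^{l'}a_io^\infty,& z_{11}&=o^\infty a_1o^{l}.\,o^{l'}a_io^\infty .
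\end{align*}
Join $z_{00},z_{10},z_{11},z_{01},z_{00}$ by arcs in local stable and unstable manifolds, alternately. As for the cross ratio of a geodesic flow \cite{Ot}, iterating these arcs gives
\[
\oint\lambda=\sum_{m\in\mathbb Z}\big(\Phi(F^mz_{11})+\Phi(F^mz_{00})-\Phi(F^mz_{10})-\Phi(F^mz_{01})\big).
\]
This is the limit of the corresponding sums for the four periodic orbits obtained by truncating the itineraries. In those sums the letters cancel. So $\oint\lambda=0$.

Let $l,l'\to\infty$ in such a way that $z_{10}$ and $z_{01}$ are at distances comparable to some $\nu\to0$ from $z_{00}$. The local invariant manifolds converge in $C^1$ to those of $z_{00}$. Hence
\[
\oint\lambda=d\lambda(z_{10}-z_{00},\,z_{01}-z_{00})+o(\nu^2).
\]
Cyclic relabelling commutes with $F$, permutes the three choices of $z_{01}$, and turns the unstable plane at $z_{00}$ by $2\pi/3$. The form $d\lambda$ pairs the stable and unstable planes nondegenerately. So for one of the three choices the first term has size comparable to $\nu^2$. This is a contradiction.
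\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Represent the shape curve of $q$ on $[0,1]$ by a word through $L$. Insert $l$ copies of the word of (c), and extend by relabelling to a bi-infinite word. By uniqueness its orbit has the symmetry $\sigma$ up to a rotation. As $J$ goes from $J_1$ to $J_2$, the lifted angle of this rotation covers $[l\theta_{\mathbf w}(J_1)+C,\ l\theta_{\mathbf w}(J_2)-C]$. These intervals cover a half-line, so the angle $2\pi m$ occurs for all large $m$. Negative $m$ are obtained by reflection.
\end{proof}

\section{Elimination of binary collisions}

We now let the three bodies arrive and leave as a binary and a single body. Put $\rho=q_2-q_1$ and $y=q_3-(q_1+q_2)/2$. Then
\[
\ddot\rho=-\frac{2\rho}{|\rho|^3}+F,\qquad \ddot y=-\frac{3y}{R^3}+f,\qquad
F=\frac{y-\rho/2}{|y-\rho/2|^3}-\frac{y+\rho/2}{|y+\rho/2|^3}.
\]
For $|\rho|\le R$ we have $F=O(|\rho|R^{-3})$ and $f=O(|\rho|^2R^{-4})$. We use $R,\varphi,h,\Gamma$ as in Section 3. For the binary we put
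\begin{gather*}
\alpha=\arg\rho,\qquad H_b=\tfrac14|\dot\rho|^2-|\rho|^{-1},\qquad G=\rho\wedge\dot\rho,\\
A=\rho/|\rho|+\tfrac i2G\dot\rho,\qquad g=\arg A-\varphi .
\end{gather*}
The vector $A$ points to the apocenter, and $J=G/2+2\Gamma/3$. At a collision of the binary $G$ vanishes. We have
\begin{equation}\label{elem}
\begin{gathered}
\dot H_b=\tfrac12\dot\rho\cdot F,\qquad \dot A=\tfrac i2(GF+\dot G\dot\rho),\\
\dot G=(\rho\wedge y)\big(|y-\rho/2|^{-3}-|y+\rho/2|^{-3}\big).
\end{gathered}
\end{equation}

We want asymptotic data also for orbits which just fail to escape. Beyond a large radius $R_0$ we therefore continue an orbit by its \emph{tail}, the solution of
\begin{equation}\label{tail}
\dot R=R^{-1/2}\chi(6+2hR-\Gamma^2/R),\quad \dot\varphi=\Gamma/R^2,\quad \dot h=\dot y\cdot f,\quad\dot\Gamma=y\wedge f
\end{equation}
and of the regularized equation for $\rho$. Here $\chi(x)=\sqrt x$ on $[5,7]$, and $\chi$ is constant on either side of this interval.

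On a tail $\dot R\asymp R^{-1/2}$. From radius $R$ on, $h$ changes by $O(R^{-3})$, the quantities $H_b,G,A,\Gamma$ change by $O(R^{-3/2})$, and $\varphi$ changes by $O(R^{-1/2})$. So they have limits $h_\infty,G_\infty,\dots$, continuous in the initial state. If $h_\infty=0$ the cutoff never acts, the tail is a true solution, and $H_{b,\infty}=-1/2$. Incoming tails are defined by time reversal. Superscripts $-$ and $+$ refer to the incoming and outgoing tails.

Suppose that real determinations of $\alpha$ and $\varphi$ are chosen at both ends of a solution. Turning these angles back to zero closes it up to a braid in $B_3$.

\begin{proposition}\label{enc}
There are a rectangle $D$ and a continuous map $(\bar h,\bar G,\bar g):D\to\mathbb R^3$, with $\bar G>0$ and with $\bar G,\bar g$ small, such that
\[
\Psi(\xi,\xi')=\big(\bar h(\xi),\ \bar h(\xi'),\ \bar G(\xi)-\bar G(\xi'),\ \bar g(\xi)+\bar g(\xi')\big)
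\]
has no zero on $\partial(D\times D)$ and has degree $\pm1$, and such that the following holds.

Fix $\beta\in B_3$, signs $\varsigma^\pm$ and a tolerance. For every integer $m$ with $|m|$ large there is a continuous family of collision-free solutions, from $R=R_0$ to $R=R_0$, with parameters $(\xi^-,\xi^+)\in D\times D$ and $J$ in a compact interval, such that:
\begin{enumerate}
\item[(a)] $G$ is bounded away from zero on the tails, and $(h_\infty^\pm,G_\infty^\pm,g_\infty^\pm)$ is within the tolerance of $(\bar h,\varsigma^\pm\bar G,\pm\varsigma^\pm\bar g)(\xi^\pm)$.
\item[(b)] For suitable continuous determinations of the angles, the braid is $\beta\Delta^{2m}$ and $\varphi^-_\infty=0$. Moreover $\varphi^+_\infty<-1$ at one end of the interval of $J$, and $\varphi^+_\infty>1$ at the other.
\end{enumerate}
\end{proposition}

We call such a family an \emph{encounter}. Its ends will be close to a collinear orbit, which has infinitely many binary collisions. The next lemma allows us to remove all of them at once.

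\begin{lemma}\label{coll}
In the one-parameter family of collinear orbits ejected from $E^+$ there is an orbit $\xi_0$ at which $h_\infty$ vanishes and changes sign. The transverse variation along $\xi_0$ with $J=0$, $G_\infty=1$, $g_\infty=0$ satisfies $G\ge2/3$ from the first binary collision on.
\end{lemma}

\begin{proof}
Let $q_1\le q_2\le q_3$. By convexity $\ddot R\le-3/R^2$. So either $\dot R$ vanishes at some time, which is an open condition, or $R\to\infty$ with $\dot R^2\ge6/R$ at all times. In the second case bodies $2$ and $3$ never collide. The homothetic orbit is of the first type.

One end of the family approaches the orbit in $r=0$ which leaves $E$ with $\rho<2R/3$. This inequality persists, because $2U\ge v^2>2U(E)$. The regularized flow on $r=0$ is gradient-like \cite{Mc74} and has no equilibrium above $E^+$, so $v\to\infty$. Hence nearby orbits reach a state with $\rho<R$, $\dot R>0$ and $R\dot R^2$ as large as we wish. While $\rho\le R$ we have $\ddot R\ge-C/R^2$, so $\dot R$ keeps half of its value. But at $\rho=R$ negative energy requires $R\dot R^2<11$. So these orbits escape with positive speed, which is also an open condition.

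By Proposition \ref{par} the parameters of escape with zero speed are isolated. So one of them, $\xi_0$, separates the two open types. A nearby tail is a true solution until $|hR|=1/2$. At that moment the sign of $h$ is that of $h_\infty$, and it decides the type. Thus $h_\infty$ changes sign.

Along $\xi_0$ the function $\rho$ has a first critical point. Otherwise, since $\dot R$ and $\dot\rho$ would stay positive, first $(R-\rho/2)^{-2}$ and then $\rho^{-2}$ would be integrable at infinity. Negative energy excludes this. The remaining assertion is invariant under scaling, so we scale to have $\rho=2$ at that point.

Before that point $\frac12\dot\rho^2-2/\rho$ increases. After it, $\frac12\dot\rho^2-2/\rho+\int_\rho^2F\,d\rho$ decreases, since $F>0$ decreases with $R$. So, with the ejection at $t=0$,
\[
\rho\le2,\qquad \dot\rho^2\le4/\rho-2,\qquad R^3\ge\tfrac{27}2t^2 .
\]
The first collision therefore occurs at a time $t_c\ge\sqrt2\,\pi>4.4$. On $[t_c,\infty)$ we obtain
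\[
R>6,\qquad \int R^{-3}dt<0.02,\qquad \tfrac34\int R^{-2}dt<0.25 .
\]

The linearization of \eqref{elem} with $J=0$ is
\[
\dot G=-\kappa\big(g-\tfrac12\dot\rho G\big),\qquad
\dot g=\big(\tfrac12F+\tfrac34R^{-2}\big)G+\tfrac12\dot\rho\,\dot G,
\]
where $\kappa=\rho R\big((R-\rho/2)^{-3}-(R+\rho/2)^{-3}\big)\le4\rho^2R^{-3}$. The four quantities $\kappa$, $\kappa|\dot\rho|/2$, $\kappa\dot\rho^2/4$ and $F/2$ are at most $16$, $6$, $2$ and $3$ times $R^{-3}$. Integrating from infinity, in the supremum norm on $[t_c,\infty)$ we get
\[
\|g\|\le0.35\|G\|+0.12\|g\|,\qquad \|G-1\|\le0.32\|g\|+0.12\|G\| .
\]
Hence $\|G-1\|\le\|G\|/4$, and so $\|G-1\|\le1/3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{enc}]
Take linearizing coordinates $(X_1,X_2,Y)$ at $E^+$ for $J=0$. Here $X_1\in\mathbb C$ belongs to the nonreal eigenvalue $\lambda$, $X_2$ is strongly stable, and $Y\in\mathbb R^2$ is unstable. By Lemma \ref{links}, $W^u(L^+)$ contains a graph $X=X^0(Y)$. We have $X_1^0(0)\ne0$, because the connecting orbit is isosceles.

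Let $Y(\mu)$ be a short arc in $W^u(E^+)$ which crosses $\xi_0$ at $\mu=0$. Let $\xi(\mu,\tau)$ be the orbit which starts on the graph and reaches $Y=Y(\mu)$ after the time $\tau+\tau_l$, where $\tau_l=2\pi l/|\operatorname{Im}\lambda|$. At that moment
\[
X_1=e^{\lambda\tau_l}\big(e^{\lambda\tau}X_1^0(0)+o(1)\big),\qquad X_2=o(e^{\lambda\tau_l})\qquad(l\to\infty).
\]
The regularized flow preserves the collinear states, and $(G,g)$ are coordinates normal to them. On a tail with $J=0$, \eqref{elem} gives $|\dot G|+|\dot g|\le CR^{-2}(|G|+|g|)$. So the relative change of $(G,g)$ on the tail is $O(R_0^{-1/2})$.

Consequently $e^{-\lambda\tau_l}(G_\infty,g_\infty)$ is as close as we wish to a fixed spiral $\mathsf Le^{\lambda\tau}$, on any bounded interval of $\tau$. Here $\mathsf L$ is a real linear isomorphism, and we take first $R_0$ large, then the interval of $\mu$ short, and then $l$ large.

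Choose a short interval of $\tau$ around a point where the spiral crosses $\{g=0,\ G>0\}$. There the spiral is an analytic graph $G=\phi(g)$. The function $\phi$ is not even, since otherwise the whole spiral would be its own mirror image. So $\phi(g)-\phi(-g)$ has an isolated zero at $0$ and changes sign there. Also $h_\infty$ has opposite signs at the two ends of the interval of $\mu$.

Let $D$ be the rectangle of the $(\mu,\tau)$, and put $(\bar h,\bar G,\bar g)=(h_\infty,G_\infty,g_\infty)$. Then $\Psi$ is homotopic, without boundary zeros, to a product of maps of degree $\pm1$. By Lemma \ref{coll}, $G>0$ on these orbits from shortly before the first collision of $\xi_0$ on. So, stopped at $R=R_0$, they are ejection segments.

Reflection changes $(h,G,g)$ into $(h,-G,-g)$, and time reversal changes it into $(h,-G,g)$. This gives families $D^\pm$ for all signs. Label $D^+$ according to the permutation of $\beta$. Choose a word through $L$ which gives the shape curve of $\beta$, and insert $l'$ copies of the word of Proposition \ref{hub}(c). For small $J_0$, Proposition \ref{hub}(a) gives a family satisfying (a). We rotate its members so that $\varphi_\infty^-=0$.

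The shape curve determines the braid up to a power of $\Delta^2$. So we can choose the determinations such that the braid is $\beta$, with $\alpha-\varphi$ bounded independently of $l'$. Then $\varphi^+_\infty=l'\theta_{\mathbf w}(J)+O(1)$ at $J=J_1,J_2$. For every large $m$ there is an $l'$ such that these values are below $2\pi m-1$ and above $2\pi m+1$ respectively. Subtracting $2\pi m$ from both outgoing angles gives (b). Negative $m$ are obtained by reflection.
\end{proof}

\section{Proof of the main theorem}

We prove Theorem \ref{gen}. Let $\beta\in B_N$ represent the given component. Scale the generalized solutions so that the intervals $t_{i+1}-t_i$ have lengths $1$ and $K$. We use $P$ periods, with $P$ large. Put $\vartheta=\theta/P$ if $S$ is the rotation by $\theta$, and $\vartheta=0$ if $S$ is the reflection. Everything attached to the window $i+4P$ is by definition the image under $S$ of what is attached to the window $i$.

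\paragraph{Choice of the encounters}
Each heavy body stands for two adjacent strands. Every generator $b_l$ involves only strands of one colliding pair. Write $\beta$ as a product of factors $b_l^{\pm1}$, and assign the factors in order to collisions of the corresponding pairs. These \emph{active} collisions are the first collisions of visits which are far apart, also cyclically. After inserting factors $b_lb_l^{-1}$, every heavy body has an active collision.

Fix a large $m$. An active collision receives the braid $b_l^{\pm1}\Delta^{2m}$, where $\Delta^2$ is the full twist of its three strands. Every other first collision of a visit receives $\Delta^{2m}$. Every second collision receives $\Delta^{-2m}$.

Next we give a sign to each interval between consecutive collisions of a heavy body. It will be the sense of rotation of the binary. Between two successive active collisions of that body there are $l$ intervals of length $1$ and $l$ intervals of an odd length $K'$. Here $K'=K$, or $K'=2K+1$ for a body at an end of the line, and we may assume $l\ge K'$. We choose the signs so that
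\begin{equation}\label{cancel}
\text{the signed lengths of these $2l$ intervals add up to zero.}
\end{equation}
If $l$ is even, each kind can add up to zero. If $l$ is odd, the long ones can add up to $K'$ and the short ones to $-K'$.

Proposition \ref{enc} provides encounters with these braids and signs. When the light body is on the left, the encounter is turned by about $\pi$. We then choose its braid accordingly and change the sign of $\rho$. We take the tolerance and $\vartheta$ small compared with $\min_{\partial(D\times D)}|\Psi|$. From now on the encounters and $P$ are fixed.

\paragraph{The unknowns}
Let $M$ be a large integer. Define $\varepsilon$ by $\sqrt2\,\varepsilon^{-3/2}=2\pi M$, so that a binary with $H_b=-1/(2\varepsilon)$ has period $1/M$. Put $d=\varepsilon^{1/4}$. The unknowns are the following.
\begin{itemize}
\item The data $W$. If $S$ is a rotation, one angle is fixed and the unknown $\kappa_1$ is added, as in Section 3.
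\item For each window $i$ and heavy body $k$, a time $t_i+s_{ik}$ and an energy $H_{ik}=-1/(2\varepsilon a_k)+c_{ik}$. Here $s_{01}=0$ and $c_{0k}=0$. There is one further unknown $\kappa_2$.
\item The parameters $(\xi^-,\xi^+,J)$ of each encounter. If a heavy body does not collide in a window, we take instead the values of $\varepsilon^{-1/2}G$ and $\arg A$ of its binary. That binary starts at time $t_i+s_{ik}$ with $\alpha=0$ and $H_b=H_{ik}$, and we put $h^\pm=0$.
\item For each window, a continuous path $Z$ giving the positions of all $N$ bodies relative to the centers of their clusters.
\end{itemize}

Given these, we compute the centers in each window from their equations of motion, with the bodies placed according to $Z$. Then we integrate the internal motion of each cluster separately, in the tidal field of the other clusters placed according to $Z$.

A triple starts at time $t_i+s_{ik}$ from the initial state of its encounter, scaled to the energy $H_{ik}$ and turned by $\varphi^-$. Its two tails follow the scaled system \eqref{tail}, with the tidal forces included in $F$ and $f$. Let $h(d)$ and $\varphi(d)$ be the values when $R=d$. For $d\le R\le2d$ we add $(h^\pm-h(d))/d$ to $dh/dR$. On the outgoing tail we also add $(\varphi^+-\varphi(d))/d$ to $d\varphi/dR$. Beyond $R=2d$ we use the true equations. From the ends of the window to the midpoints we use \eqref{nbd}.

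Let $\mathcal E$ be the internal energy of the triple at $R=2d$, minus $H_{ik}$, minus the work done by the tidal forces. It vanishes if neither the cutoff nor the added terms act. For a lone binary put $\mathcal E=0$.

\paragraph{The equations}
We impose the following conditions. The last four are imposed at every midpoint, between the forward motion from the window $i$ and the backward motion from the window $i+1$.
\begin{enumerate}
\item[(E1)] $Z$ equals the computed internal motion.
\item[(E2)] $\varepsilon(h(d)-h^\pm)=0$ on each tail, and $\varphi(d)=\varphi^+$ on each outgoing tail.
\item[(E3)] The states of the single bodies and of the centers of the binaries agree. At one fixed midpoint the jump $\kappa_1ix$ is allowed.
\item[(E4)] The values of $\varepsilon^{-1/2}G$ and of $\arg A$ agree.
\item[(E5)] $(\alpha_{\rm forward}-\alpha_{\rm backward})/(2\pi M)=\pm(t_{i+1}-t_i)$, with the sign of the interval.
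\item[(E6)] The values of $H_b-\mathcal E$ agree. For $k=1$ at the fixed midpoint they may differ by $\kappa_2$.
\end{enumerate}
The angles are the continuations of the determinations in Proposition \ref{enc}.

\paragraph{The limit $\varepsilon\to0$}
In the units of the encounter, the tidal forces are $O(\varepsilon^3R)$ on $y$ and $O(\varepsilon^3|\rho|)$ on $\rho$. The tails end at $R=O(\varepsilon^{-3/4})$. So the tidal forces change $\Gamma$ by $O(\varepsilon^{3/8})$, change $h$ by $O(\varepsilon^{3/2})$, and change $H_b,G,A$ by $O(\varepsilon^{15/8})$. The encounter stays collision-free, and the scaled data at $R=d$ converge to the asymptotic data of Proposition \ref{enc}.

We return to the original units. The radius $2d$ is reached in time $o(1)$. At that moment
\[
h=h^\pm+o(1),\quad\varphi=\varphi^\pm+o(1),\quad\Gamma=O(\varepsilon^{1/2}),\quad H_b-\mathcal E=H_{ik}-\tfrac23h^\pm+o(1).
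\]
Afterwards the force $f=O(\varepsilon^2R^{-4})$ changes $h$ by $O(\varepsilon^2d^{-3})$ and $\Gamma$ by $O(\varepsilon^2d^{-3/2})$. The part $O(\varepsilon^{1/2})$ of $\Gamma$ changes $\varphi$ by $O(\varepsilon^{1/2}d^{-1/2})$. All these tend to zero. So if the unknowns converge, every limit of $y$ solves \eqref{int}, and $y$ converges by uniqueness.

By \eqref{elem}, beyond $R=2d$ the energy $H_b$ changes by $O(\varepsilon^{1/2}d^{-3/2})=O(\varepsilon^{1/8})$. The quantities $\varepsilon^{-1/2}G$ and $A$ change by $o(1)$. So the binary never collides, and it turns at its Kepler frequency up to a factor $1+o(1)$.

The computed paths are equicontinuous, uniformly in $\varepsilon$. Thus the equations form a compact homotopy up to $\varepsilon=0$, and it suffices to compute the Leray--Schauder degree of the limit.

\paragraph{The degree}
We let $s=(s_{0k})$ range over $\mathcal B$. We keep $s_{ik}-s_k$, $a_k-1$, $\kappa_1$ and the distance from $W$ to the data of $x^{s,\vartheta}$ small. The unknowns $c_{ik},\kappa_2$ lie in a large ball. The path $Z$ lies in a ball which the contraction of Section 3 maps into its interior. The data of a lone binary lie in a rectangle, with $G\ne0$, whose interior contains all the values that (E2) and (E4) allow.

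In the limit the first part of (E2) reads $h^\pm_\infty=0$. This implies $H_{b,\infty}=-1/2$. So we may deform $H_{b,\infty}$ to $-1/2$ in (E5) without changing the zeros. The system can then be solved in steps.
\begin{enumerate}
\item (E5) becomes
\[
a_k^{-3/2}(t_{i+1}+s_{i+1,k}-t_i-s_{ik})=t_{i+1}-t_i .
\]
Summing over $i$ gives $a_k=1$, and then $s_{ik}=s_k$. This solution is nondegenerate.
\item (E1) and (E3) become the matching equations. For each $s$ they have the solution $x^{s,\vartheta}$, which is nondegenerate by Proposition \ref{outer}(b). If $S$ is the reflection we apply (b) with $2P$, and note that the rotation field does not have the symmetry $S$.
\item (E6) becomes $c_{ik}-\frac23h^+_{ik}=c_{i+1,k}-\frac23h^-_{i+1,k}$, apart from $\kappa_2$. This determines the $c_{ik}$ and $\kappa_2$ linearly, and leaves $B_k(s,\vartheta)=0$ for $k\ne1$.
\item The second part of (E2) becomes $\varphi^+_\infty=\varphi^+-\varphi^-$. The right side is small. So the difference has opposite signs at the two ends of the interval of $J$.
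\item After using this and eliminating the lone binaries, $h_\infty^\pm=0$ and (E4) become small perturbations of $\Psi=0$. There is one copy for each interval between consecutive collisions of a heavy body.
\end{enumerate}
Each substitution can be made by a homotopy without boundary zeros. So, up to sign, the degree is that of Proposition \ref{outer}(c) times a power of $\deg\Psi$. It is not zero. Hence (E1)--(E6) have a solution for every large $M$.

\paragraph{The zeros are solutions}
By (E2) the added terms vanish. In the units of the encounter we then have $h=O(R^{-3}+\varepsilon)$ on the tails. So $hR$ is small, the cutoff does not act, and $\mathcal E=0$. By (E1) all pieces solve \eqref{nbd}.

The state of a binary is determined by $H_b$, $G$, $\arg A$ and $\alpha$ modulo $2\pi$. So the pieces fit together, except possibly at the fixed midpoint. There conservation of the angular momentum gives $\kappa_1=0$. The two states now differ only in $H_b$ for one binary, and they have the same total energy. With the other coordinates fixed, $\partial\rho/\partial H_b=O(\varepsilon^2)$, so the total energy is strictly increasing in $H_b$. Hence $\kappa_2=0$. We have obtained a collision-free solution whose unordered configuration has the symmetry $S$.

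\paragraph{The braid}
Outside the encounters, the single bodies and the binaries lie in disjoint vertical strips of the rotating frame, in their fixed order. So the only braiding there is the turning of the binaries. By (E5) a binary makes exactly $\pm M$ full turns per unit of length of an interval.

These turns commute with the full twists of the triples that contain the binary, and with all braids of other triples. So the factors $\Delta^{\pm2m}$ of each visit cancel. By \eqref{cancel}, the turns of each binary cancel between its active collisions. These cancellations respect the symmetry $S$. What remains is the product of the factors $b_l^{\pm1}$, which is $\beta$.

The ratio of the smallest to the largest mutual distance on the orbit is positive and tends to zero as $M\to\infty$. So infinitely many of these solutions are distinct. This proves Theorem \ref{gen}, and with it Theorem \ref{main}. \qed

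\section*{Appendix A: Simultaneous binary collisions}

Let $N\ge6$ and $\vartheta=0$, so that all motions are collinear. We show that
\begin{equation}\label{exp}
B_k(s)=(\mathsf Hs)_k+c\sum_l\beta_{kl}\operatorname{sgn}(s_k-s_l)|s_k-s_l|^{8/3}+o(|s|^{8/3}).
\end{equation}
Here $\mathsf H$ is symmetric and $c\ne0$. The coefficients $\beta_{kl}=\beta_{lk}\ge0$ are positive if $k\ne l$ collide at a common visit. The exponent $8/3$ is the one found in the regularization of simultaneous binary collisions by Mart\'{\i}nez and Sim\'o; see \cite{DD}.

Assume \eqref{exp}, and suppose that $B(s)=0$ for a small $s\ne0$. Let $s'$ be the orthogonal projection of $s$ to $\ker\mathsf H$. Then $s-s'=O(|s|^{8/3})$, and so
\[
0=B(s)\cdot s'=c\sum_{k<l}\beta_{kl}|s_k-s_l|^{11/3}+o(|s|^{11/3}).
\]
Since $n\ge4$, some heavy body collides at every visit. As $s_1=0$, the sum is at least a constant times $|s|^{11/3}$. This contradiction shows that the zero is isolated.

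To prove \eqref{exp}, consider one window, centered at $t=0$. Let $X,V$ be the positions and velocities of the centers. The force function between different clusters is analytic and has the form
\[
U_0(X)+\sum_kU_k(X,R_k)+\sum_{k<l}\frac{8R_k^2R_l^2}{3|X_k-X_l|^5}+O(|R|^5),\qquad U_k=O(R_k^2).
\]
Let $h_k$ and $\tau_k$ be the energy and the collision time of the osculating Kepler motion of the pair $k$. Put $z_k=(t-\tau_k)^{1/3}$, the real cube root. Then $R_k$ is $z_k^2$ times an analytic function of $h_kz_k^2$. The equations for $(\tau,h,X,V)$ are analytic in $(h,X,V,z)$, and $\dot\tau_k=O(z_k^6)$.

Replace $h_k$ by $h_k-\frac32U_k$. The only terms of degree $1$ to $5$ in $z$ are then multiples of $z_k^4$ and $z_kz_l^4$. We remove the former by adding multiples of $z_k^7$ to $h_k$ and $V$. This does not change $h_k^\pm$, and we use the new value of $V$ at $t=0$ as a datum. In the new variables $Y$ the system is
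\[
\dot Y=\mathcal G_0(X,V)+\mathcal G_5+O(|z|^6).
\]
The term $\mathcal G_5$ has only $h$-components, namely $\sum_l\beta'_{kl}(X)z_kz_l^4$ with $\beta'_{kl}=\beta'_{lk}>0$ for $l\ne k$.

Let $\nu$ be the distance of $(W,s)$ from the unperturbed data. By Gronwall's inequality, $Y$ deviates by $O(\nu)$ from the unperturbed solution for $t>0$. Here we continue $h_k$ from its outgoing value to the times $0<t<s_k$, which causes an error $O(\nu^3)$.

Expand the right side to second order in the deviation. The coefficients are integrable in $t$, since those from $\mathcal G_5$ are $O(t^{2/3})$ and $O(t^{-1/3})$. So the truncated equation has a flow from $0$ to $T$ which is smooth in the initial value. The remainder from $\mathcal G_5$ is $O(\nu^2t^{-1/3}\min(1,\nu/t))$. The other remainders have integral $O(\nu^3|\log\nu|)$.

The main remainder is concentrated at times of order $\nu$. By the substitution $t=\nu t'$ and dominated convergence, its effect, up to $o(\nu^{8/3})$, is to replace the datum $h_k^+$ by $h_k^++\psi_k^+(s)$, where
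\[
\psi_k^\pm(s)=\sum_l\beta'_{kl}\ \mathrm{f.p.}\!\int_{s_k}^{\pm\infty}(t-s_k)^{1/3}(t-s_l)^{4/3}dt .
\]
The finite part means that we subtract the integral from $0$ of the second-order Taylor polynomial in $s$. The same holds for $t<0$ with $\psi_k^-$.

Thus the matching equations are smooth in the corrected data, up to $o(\nu^{8/3})$, and their linear part is invertible. So $h^\pm+\psi^\pm$ is a smooth function of $s$ up to $o(|s|^{8/3})$.

The difference $\psi_k^+-\psi_k^-$ is $\sum_l\beta'_{kl}I(s_k,s_l)$, where $I$ is the finite part over $\mathbb R$. The function $I$ is odd, homogeneous of degree $8/3$, and invariant under common translations. It is not zero, since
\[
\partial_{s_k}\partial_{s_l}^2I=-\frac4{27}\int_{\mathbb R}|t-s_k|^{-2/3}|t-s_l|^{-2/3}dt .
\]
Summing over the windows gives \eqref{exp}. There is no constant or quadratic term, because $B$ is odd.

Finally, the symplectic product of two first-order variations is constant between collisions. A pair contributes $\frac23dh_k\wedge d\tau_k$ to it. The jumps of this product over a period add up to zero. This says that $\sum_kdB_k\wedge ds_k=0$ at $s=0$, so $\mathsf H$ is symmetric.

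\section*{Appendix B: The case of five bodies}

For $N=5$ the masses are $(2,1,2)$. There is one shift $s=s_2$, and there are no simultaneous collisions. We may move the windows together with the collisions, so that the long intervals have lengths $1\pm s$. Then $B_2$ is defined on an interval of $s$ independent of $\delta$. It is analytic in $s$, by the Levi-Civita regularization. It is continuous in $\delta\ge0$, since $h$ changes by $O(\delta^{4/3})$ on a short interval. So it suffices to show that $B_2\not\equiv0$ for $\delta=0$.

We first compare actions, as in the global estimate of \cite{Sh}. By Gordon's theorem \cite{Go}, an ordered collinear loop of period $2$ with a triple collision has at least the action of the homothetic Euler loop. That loop has equal gaps $r_1=r_2$. Shift one gap in time by half a period. The kinetic term $\frac45\int\dot r_1\dot r_2$ decreases strictly. The term $\int4/(r_1+r_2)$ does not increase, by convexity, and the other terms do not change. The new loop has the prescribed collisions. So the loop of Lemma \ref{exist} has smaller action than any ordered collinear loop with a triple collision.

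Suppose that $B_2\equiv0$. Then $B_1\equiv0$ too, and the $x^{s,0}$ are periodic solutions of the regularized collinear problem. The collinear part of $Q$ is positive along every collinear generalized solution. So the branch continues analytically to a maximal interval $[0,s_*)$ with $s_*\le1$, and $B_2=0$ on it. These solutions have the same period, hence the same action and, by the virial identity, the same energy.

A subsequence converges uniformly as $s\to s_*$, and the limit has no larger action. So the limit has no triple collision. In particular $s_*<1$, since at $s=1$ the two collisions are simultaneous. The solutions therefore stay in a compact part of the regularized energy level. The limit is a periodic solution with the same number of collisions, because collisions are simple zeros of the Levi-Civita coordinates. Hence the branch extends beyond $s_*$, which is a contradiction.

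\end{document}
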